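\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dl}[1]{\ensuremath{\mathcal{#1}}}
\newcommand{\ALCSCC}{\dl{ALCSCC}}
\newcommand{\ALCISCC}{\dl{ALCISCC}}
\newcommand{\ALCIQt}{\ensuremath{\mathcal{ALCIQ}t}}
\newcommand{\ALCOIF}{\dl{ALCOIF}}
\newcommand{\ALCHOIQ}{\dl{ALCHOIQ}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\kb}{\mathcal{K}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\suc}{\mathit{succ}}
\newcommand{\Ack}{\textsc{Ackermann}}
\newcommand{\TwoExp}{\textsc{2ExpTime}}
\newcommand{\Lt}{\mathrm{Lt}}
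\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\Lex}{\mathrm{Lex}}
\newcommand{\Neq}{\mathrm{Neq}}
\newcommand{\Act}{\mathrm{Act}}
\newcommand{\Cell}{\mathit{Cell}}
\DeclareMathOperator{\nxt}{next}
\DeclareMathOperator{\prv}{prev}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\new}{new}
\DeclareMathOperator{\down}{down}
\DeclareMathOperator{\hgt}{ht}

\title{Query Answering in Description Logics with\\
Unrestricted Global Cardinality Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Baader, Bednarczyk, and Rudolph proved that finite entailment of conjunctive
queries is decidable in the description logic $\ALCSCC$ if the global
cardinality constraints have a restricted form, which rules out constant upper
bounds and nominals. We remove this restriction and determine the effect of
adding inverse roles. With arbitrary global constraints, query entailment in
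$\ALCSCC$ is \TwoExp-complete. With inverse roles, it is undecidable, even for a
fixed query. If inverse roles are allowed, but local constraints compare
cardinalities only with constants, then it is \Ack-complete. In particular,
finite query entailment is decidable in $\ALCHOIQ$, which combines nominals,
inverse roles, and number restrictions. The same constructions show that query
entailment in $\ALCHOIQ$ over arbitrary models, previously known to be decidable
and co-\textsc{N2ExpTime}-hard, is \Ack-complete as well.
\end{abstract}

\section{Introduction}

Description Logics (DLs) can count in two ways. A \emph{local} constraint counts
the role successors of one element. In the DL $\ALCSCC$ \cite{Baad17}, for
example, the inclusion
\[
\mathit{Ward}\sqsubseteq \suc(|\mathit{patient}|\leq 4\cdot|\mathit{staff}\cap\mathit{Nurse}|)
\]
says that no ward has more than four patients per nurse. A \emph{global}
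constraint counts elements of the whole domain, which is assumed to be finite.
Boolean combinations of linear constraints of this kind, such as
\[
|\mathit{Doctor}|\leq|\mathit{Nurse}|\ \wedge\ |\mathit{Nurse}|\leq 200,
\]
are called extended cardinality boxes (ECBoxes) \cite{BaEc17}.

Baader, Bednarczyk, and Rudolph \cite{BBR20} studied conjunctive query (CQ)
entailment in this setting. They showed that it is undecidable if one constraint
may mix local and global counts. If the two are kept apart, they obtained
\textsc{ExpTime}-completeness, but only for \emph{extended restricted}
cardinality boxes (ERCBoxes). An ERCBox remains true when all cardinalities are
multiplied by the same positive integer, and their model construction depends on
this. Thus the first conjunct of our example is allowed, whereas the second is
not, and neither are nominals. They also asked about the effect of inverse roles.
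For satisfiability, this question has since been studied in guarded two-variable
logic. With local constraints, the problem is decidable \cite{BOPT21} and in fact
\textsc{ExpTime}-complete \cite{BLT25}, and Benedikt, Lu, Perry, and Tan
\cite{BLPT26} recently proved that it stays decidable when unmixed global
constraints are added.

For query entailment, ECBoxes and inverse roles together lead to an older problem,
since they subsume the DL $\ALCOIF$ with nominals, inverses, and functionality.
Over \emph{arbitrary} models, Rudolph and Glimm \cite{RG10} proved query
entailment decidable for $\ALCOIF$ and its extension $\ALCHOIQ b$. Their argument
combines two semi-decision procedures and gives no complexity bound. Glimm,
Kazakov, and Lutz \cite{GKL11} proved co-\textsc{N2ExpTime}-hardness. Over
\emph{finite} models, decidability is known when one of the three features is
missing \cite{PH09,GIM18}, whereas entailment of unions of CQs is undecidable if
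transitive roles and role hierarchies are added \cite{Rud16}. To the best of our
knowledge, decidability for $\ALCOIF$ itself has remained open.

In this paper we classify query entailment with respect to arbitrary ECBoxes. For
$\ALCSCC$, the restriction made in \cite{BBR20} can be dropped, and the problem
becomes \TwoExp-complete (Theorem~\ref{thm:alcscc}). Adding inverse roles makes it
undecidable (Theorem~\ref{thm:undec}). Our main result concerns the fragment
$\ALCIQt$, which keeps inverse roles and ECBoxes, but compares local counts only
with constants. Here finite query entailment is decidable and \Ack-complete
(Theorem~\ref{thm:finite}). The lower bound already holds for $\ALCOIF$, and the
upper bound covers $\ALCHOIQ b$. For these two logics, both bounds also hold over
arbitrary models (Theorem~\ref{thm:arbitrary}), which closes the gap left by
\cite{RG10,GKL11}. All lower bounds hold for single CQs, and all upper bounds for
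unions of CQs.

\section{The logics}\label{sec:logics}

We fix finite sets of concept names, role names, and individual names, the last of
which we assume to be non-empty. A \emph{role} is a role name $r$ or its inverse
$r^-$.

\begin{definition}
$\ALCISCC$ \emph{concepts} are formed from concept names using $\sqcap$, $\sqcup$,
$\neg$, and \emph{successor expressions} $\suc(\mathit{Con})$. Here $\mathit{Con}$
has one of the forms $s=t$, $s\subseteq t$, $k=\ell$, $k<\ell$, or
$N\,\mathsf{dvd}\,\ell$, where $s,t$ are Boolean combinations of roles and
concepts, $N$ is an integer, and $k,\ell$ are integer linear combinations of $1$
and cardinalities $|s|$. At an element $d$, the constraint is evaluated in the
universe of all $e$ such that $(d,e)\in R^\I$ for some role $R$. A role $R$ denotes
the set $R(d)$ of $R$-successors of $d$, and a concept $C$ denotes the set of those
members of the universe that lie in $C^\I$.

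In $\ALCSCC$, only role names are used, both in the syntax and in the definition
of the universe. $\ALCIQt$ is the fragment of $\ALCISCC$ whose successor
expressions have the form $\suc(|s|\geq N)$.
\end{definition}

The last name follows \cite{BDB19}. We use $\exists R.C$, $\forall R.C$, and
$({\leq}\,1\,R)$ as the usual abbreviations. An \emph{ECBox} is a Boolean
combination of constraints $k=\ell$, $k<\ell$, and $N\,\mathsf{dvd}\,\ell$, where
$k,\ell$ are integer linear combinations of $1$ and terms $|C|$ denoting $|C^\I|$.
A \emph{knowledge base} $\kb=(\A,\T,\E)$ consists of an ABox, a TBox, and an ECBox.
Numbers are written in binary.

We call $\E$ \emph{nominal} if it is a conjunction of constraints $|C|=1$. With
nominal ECBoxes, $\ALCIQt$ expresses $\ALCHOIQ b$, that is, $\dl{ALC}$ with role
hierarchies, nominals, inverses, qualified number restrictions, and safe Boolean
combinations of roles. By $\ALCOIF$ we mean $\dl{ALC}$ with inverse roles, axioms
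$\top\sqsubseteq({\leq}\,1\,R)$, and nominal ECBoxes.

A CQ is an existentially closed conjunction of atoms $A(x)$ and $r(x,y)$, and a UCQ
is a disjunction of CQs. Complex concepts in queries can be given names in the
TBox, so we assume that $A$ is a concept name occurring in $\kb$. A
\emph{countermodel} for $\kb$ and $q$ is a model of $\kb$ in which $q$ has no match.
The query is \emph{finitely entailed} if there is no finite countermodel. For
$\ALCIQt$ with nominal ECBoxes, infinite interpretations make sense too, and we
also consider entailment \emph{over arbitrary models}.

Let $F_0(t)=t+1$ and $F_{i+1}(t)=F_i^t(t)$, where the exponent denotes iteration.
The class \Ack{} consists of the problems decidable in time $F_e(e)$, where $e$ is
a primitive recursive function of the input size. Hardness refers to primitive
recursive reductions, so an \Ack-hard problem has no primitive recursive algorithm
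\cite{Sch16}.

We handle cardinality constraints with two standard tools (see \cite{EW20} for the
use of the Steinitz lemma in integer programming).

\begin{observation}\label{obs:linear}
Let $\phi(\boldsymbol z)$ be a Boolean combination of linear equations,
inequalities, and divisibility constraints, with a solution $\boldsymbol z_0$.
There is an integer system $A\boldsymbol z+B\boldsymbol y=\boldsymbol b$ of size
polynomial in $\phi$ such that $\boldsymbol z_0$ extends to a solution with
$\boldsymbol y$ over $\Nat$, and every $\boldsymbol z$ that so extends satisfies
$\phi$.
\end{observation}

Indeed, for each atom of $\phi$ we use slack variables to state the relation ($<$,
$=$, or $>$) or the remainder that it has at $\boldsymbol z_0$.

\begin{lemma}\label{lem:zerosum}
A finite family of vectors in $\{-M,\dots,M\}^d$ with sum zero can be partitioned
into subfamilies that have sum zero and at most $(2dM+1)^d$ members.
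\end{lemma}

\begin{proof}
By the Steinitz lemma \cite{GS80}, the family can be ordered so that all partial
sums have maximum norm at most $dM$. If it has more than $(2dM+1)^d$ members, two
non-empty partial sums coincide. This splits it into two smaller families with sum
zero, and we use induction.
\end{proof}

\section{Undecidability of querying in \ALCISCC}

A query that must not match can only forbid edges. Together with counting, however,
it can force a role to be a linear order, and the number of pairs in such an order
is quadratic in the number of elements. Consider the CQ
\[
q_\triangle=\exists x,y,z,u.\ a(x,u)\wedge b(y,u)\wedge f(z,y)\wedge r(x,z)
\]
and the knowledge base $\kb_\triangle(H,O,U)$ that consists of $|O|=1$ and
\begin{align*}
H&\sqsubseteq \forall r.H\sqcap\suc(|r\cap r^-|=0)\sqcap({\leq}\,1\,f)
   \sqcap\forall a.U\sqcap\suc(|a|=|r|),\\
O&\sqsubseteq H\sqcap\suc(|b|=0),\\
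H\sqcap\neg O&\sqsubseteq\exists r^-.O\sqcap\exists f^-.H\sqcap\suc(|b|=|r|+1),\\
U&\sqsubseteq({\leq}\,1\,a^-)\sqcap\exists a^-.H\sqcap\exists b^-.H.
\end{align*}
The elements of $U$ are tokens, by which each element of $H$ passes its number of
$r$-successors on to the next one.

\begin{lemma}\label{lem:triangle}
For every $m\geq1$, there is a finite countermodel for $\kb_\triangle$ and
$q_\triangle$ with $|H^\I|=m$. Every such countermodel satisfies $|U^\I|=m(m-1)/2$.
\end{lemma}

\begin{proof}
For the first claim, take $H^\I=\{h_1,\dots,h_m\}$ and $O^\I=\{h_1\}$, with edges
$r(h_i,h_j)$ for $i<j$ and $f(h_i,h_{i+1})$ for $i<m$. For each $i<m$, add $m-i$
elements $u\in U^\I$ with $a(h_i,u)$ and $b(h_{i+1},u)$. All axioms hold. A match
would identify $x$ and $z$, but $r$ has no loops.

Now let $\I$ be any finite countermodel with $|H^\I|=m$. By induction on $i\leq m$,
we find distinct $h_1,\dots,h_i\in H^\I$ such that $O^\I=\{h_1\}$,
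\[
r(h_j)=H^\I\setminus\{h_1,\dots,h_j\}\ \ (j\leq i),\qquad
f(h_j)=\{h_{j+1}\}\ \text{ and }\ b(h_{j+1})=a(h_j)\ \ (j<i).
\]
The case $i=1$ follows directly from the axioms. Let $i<m$. Then $a(h_i)$ has
$m-i\geq1$ elements. Take $u\in a(h_i)$ and a $b$-predecessor $y\in H^\I$ of $u$.
Since $b(h_1)=\emptyset$ and $h_i$ is the only $a$-predecessor of $u$, we have
$y\notin\{h_1,\dots,h_i\}$. Hence $y$ has an $f$-predecessor $z\in H^\I$, and
$z\notin\{h_1,\dots,h_{i-1}\}$. As $q_\triangle$ has no match, $z\notin r(h_i)$, and
so $z=h_i$. Thus $y$ is the unique $f$-successor of $h_i$, whichever $u$ was chosen,
and $a(h_i)\subseteq b(y)$. Asymmetry of $r$ gives
$r(y)\subseteq H^\I\setminus\{h_1,\dots,h_i,y\}$. Therefore
\[
m-i\leq|b(y)|=|r(y)|+1\leq m-i,
\]
both inclusions are equalities, and we can put $h_{i+1}=y$. Finally, the sets
$a(h_i)$ partition $U^\I$, so $|U^\I|=\sum_i(m-i)$.
\end{proof}

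\begin{theorem}\label{thm:undec}
Finite entailment of the fixed CQ $q_\triangle$ from $\ALCISCC$ knowledge bases is
undecidable.
\end{theorem}

\begin{proof}
Let $t(y)=y(y+1)/2$. We have $t(y+z)=t(y)+t(z)+yz$. By the undecidability of
Hilbert's tenth problem \cite{Mat93}, it is thus undecidable whether a system of
equations of the forms $x=1$, $x=y+z$, and $x=t(y)$ is solvable over $\Nat$.
Represent each variable $x$ by $|A_x|$ for a concept name $A_x$. Equations of the
first two forms go into the ECBox. For each equation $x=t(y)$, add
$\kb_\triangle(H,O,U)$ with fresh $H,O,U$, together with $|H|=|A_y|+1$ and
$|U|=|A_x|$. By Lemma~\ref{lem:triangle}, a finite countermodel yields a solution.
Conversely, a solution yields a countermodel, namely the disjoint union of the
structures from that lemma and of isolated instances of the concepts $A_x$.
\end{proof}

\section{Ackermann-hardness of querying in \ALCOIF}

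Without local arithmetic, we can still force a linear order of Ackermannian
length. As in \cite{GKL11}, the query compares addresses, while a nominal and an
inverse functional role make elements with equal addresses coincide. Our addresses,
however, consist of \emph{pointers to earlier elements}. Once the order on an
initial segment is stored in the model, the query can tell the next element from
all others, and this allows us to store the order on a longer segment.

We first note that a standard selector construction lets us work with UCQs.

\begin{lemma}\label{lem:ucq}
In $\ALCOIF$, UCQ entailment reduces to CQ entailment in polynomial time, both over
finite and over arbitrary models.
\end{lemma}

\begin{proof}
Let $q=q_1\vee\dots\vee q_m$, where the $q_i$ have disjoint variables. We may assume
that each $q_i$ is connected. To achieve this, add $|S|=1$ and
$\top\sqsubseteq\exists s.S$ for fresh $S$ and $s$, and join all variables of $q_i$
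by $s$ to a new variable $w_i$.

Relativize the knowledge base to a fresh concept name $B$: keep the functionality
axioms, replace each other inclusion $C\sqsubseteq D$ by $B\sqcap C\sqsubseteq D$
and each $|C|=1$ by $|B\sqcap C|=1$, assert $B$ for all individuals, and add
$B\sqsubseteq\forall R.B$ for all old roles $R$. Add an individual $d$ for which all
old concept names and a loop in every old role are asserted. For $i\leq m$, add an
individual $z_i$ and fresh names $Z_i,e_i$, with $Z_i(z_i)$, $|Z_i|=1$,
$B\sqsubseteq\exists e_i.Z_i$, and $e_j(d,z_i)$ for all $j\neq i$. The new query is
$\bigwedge_i(q_i\wedge e_i(w_i,z))$.

In a model of the new knowledge base, $B$ induces a model of the old one. If $q_i$
matches there, we extend the match by sending $z$ to $z_i$ and all other $q_j$
to $d$. Conversely, extend an old countermodel by new elements $d,z_1,\dots,z_m$ and
only the required edges. A match would send $z$ to some $z_i$, and hence $w_i$ and
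all of $q_i$ into the old countermodel.
\end{proof}

\paragraph{Addresses.}
Fix $k\geq1$ and let $T=F_k(2)$. We give the positions $t=2,3,\dots$ addresses
$\alpha(t)\in\Nat^k$ by
\[
\alpha(t+1)=(\alpha_1(t),\dots,\alpha_{j-1}(t),\ \alpha_j(t)-1,\ t,\dots,t),
\]
where $j$ is the last index with $\alpha_j(t)>0$. For $t=1$ we put $j=0$, which
means that $\alpha(2)=(1,\dots,1)$. The addresses decrease lexicographically, and
the entries of $\alpha(t)$ are smaller than $t$. The positions whose addresses share
a prefix of length $k-i$ form an interval. If this interval starts at $t$, then it
ends at $F_i(t)-1$. Indeed, for $i>0$ the next entry runs through $t-1,\dots,0$ and
cuts it into $t$ intervals of the previous kind. Hence the last position, with
address $(0,\dots,0)$, is $T-1$. We also see that
\begin{equation}\label{eq:range}
\text{$\alpha_j(t)$ precedes all positions whose addresses share the first $j-1$
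entries of $\alpha(t)$.}
\end{equation}

\paragraph{The knowledge base and the query.}
The TBox makes the roles $\nxt$, $\prv=\nxt^-$, $a_1,\dots,a_k$, $\new$, $\down$,
$\row$, and $\col$ total and functional, so we write them as function symbols. It
also provides a name for the complement of each concept name. The ECBox is
$|Z|=1\wedge|O|=1$. The concept names $Z$, $O$, and $R$ stand for position $0$,
position $1$, and the remaining positions.

A \emph{condition} is a formula built with $\wedge$, $\vee$, and $\exists$ from
equations between terms and literals $A(t)$, $\neg A(t)$. Over models of the TBox,
its existential closure is equivalent to a UCQ of at most exponential size. We
\emph{forbid} a condition by adding this UCQ to the query. We use the following
conditions, where $0\leq j\leq k$ and, in the definition of $J_j$, $j\geq1$:
\begin{align*}
\Lt(x,y)&=\exists u\,(\Cell(u)\wedge\col u=x\wedge\row u=y),\\
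\Eq_j(x,y)&=\textstyle\bigwedge_{1\leq i\leq j}a_ix=a_iy,\\
\Lex_j(x,y)&=\textstyle\bigvee_{1\leq i\leq j}(\Eq_{i-1}(x,y)\wedge\Lt(a_ix,a_iy)),\\
J_0(x)&=O(x),\qquad
J_j(x)=R(x)\wedge\neg Z(a_jx)\wedge\textstyle\bigwedge_{i>j}Z(a_ix),\\
\Act(x)&=Z(x)\vee J_0(x)\vee\dots\vee J_k(x).
\end{align*}
The condition $\Neq(x,y)$ says that $x$ and $y$ disagree on one of $Z,O,R$, or that
both are in $R$ and $\Lex_k(x,y)\vee\Lex_k(y,x)$ holds.

Let $\gamma,\gamma'$ be Boolean combinations of literals. The rule
$\gamma\Rightarrow\gamma'$ forbids $\gamma\wedge\neg\gamma'$, and the rule
$\gamma\Rightarrow t\doteq t'$ forbids $\gamma\wedge\Neq(t,t')$. Call an element $x$
\emph{pinned} if $\Neq(x,y)$ holds for all $y\neq x$. In a countermodel, a rule of
the second kind enforces true equality whenever one of its two sides is pinned. Our
rules are the following.
\begin{itemize}
\item[(A1)] $Z$, $O$, and $R$ are pairwise disjoint. Moreover,
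 $Z(x)\Rightarrow O(\nxt x)$, $J_j(x)\Rightarrow R(\nxt x)$ for $0\leq j\leq k$, and
 $R(x)\Rightarrow\bigvee_{j=0}^kJ_j(\prv x)$.
\item[(A2)] For $0\leq j\leq k$ and $1\leq i\leq k$:
 $J_j(x)\Rightarrow a_i(\nxt x)\doteq t$, where $t$ is $a_ix$ if $i<j$, it is
 $\prv(a_ix)$ if $i=j$, and it is $x$ if $i>j$.
\item[(A3)] For $1\leq j\leq k$: $R(x)\Rightarrow Z(a_jx)\vee O(a_jx)\vee R(a_jx)$,
 and we forbid
 \[
 R(x)\wedge R(a_jx)\wedge(\Eq_{j-1}(a_jx,x)\vee\Lex_{j-1}(a_jx,x)).
 \]
\item[(A4)] $\Act(x)\Rightarrow\Cell(\new x),\ \col(\new x)\doteq x,\
 \row(\new x)\doteq\nxt x$.
\item[(A5)] $\Cell(u)\wedge\Act(\row u)\Rightarrow\Cell(\down u)$,
 $\col(\down u)\doteq\col u$, $\row(\down u)\doteq\nxt(\row u)$.
\end{itemize}

The \emph{intended structure} consists of the positions $0,\dots,T-1$ and the cells
$(r,s)$ with $0\leq r<s<T$. It has $\nxt t=t+1\bmod T$, $a_jt=\alpha_j(t)$,
$\new t=(t,t+1)$, $\down(r,s)=(r,s+1)$, $\col(r,s)=r$, and $\row(r,s)=s$. Wherever
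this leaves a function undefined, it is the identity. This is a finite
countermodel: $\Lt$ is the order on positions, $\Neq$ is irreflexive, the equations
in the rules are true, and (A3) follows from \eqref{eq:range}.

\begin{lemma}\label{lem:chain}
Consider any countermodel, finite or not. Let $c_0$ be the element of $Z$, and let
$c_{t+1}=\nxt c_t$. Then $c_0,\dots,c_{T-1}$ are distinct and pinned, and
$c_0,\dots,c_{T-2}$ satisfy $\Act$.
\end{lemma}

\begin{proof}
We say that $y$ \emph{agrees with $\alpha$ up to $i$} if $a_ly=c_{\alpha_l}$ for all
$l\leq i$. It \emph{drops below $\alpha$ at $l$} if it agrees with $\alpha$ up to
$l-1$ and $a_ly=c_r$ for some $r<\alpha_l$. We prove the following by induction on
$t=1,\dots,T-1$.
\begin{itemize}
\item[(I1)] $c_0,\dots,c_t$ are distinct, and for $2\leq s\leq t$ the element $c_s$
 lies in $R$ and agrees with $\alpha(s)$ up to $k$.
\item[(I2)] If $t\geq2$, every $y\in R\setminus\{c_2,\dots,c_t\}$ drops below
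 $\alpha(t)$ at some index.
\item[(I3)] $c_0,\dots,c_t$ are pinned.
\item[(I4)] $\Lt(c_r,c_s)$ holds for all $r<s\leq t$.
\end{itemize}
For $t=1$, the elements $c_0,c_1$ are pinned because $Z$ and $O$ are singletons, and
then (A4) gives (I4).

Assume the claims for some $t<T-1$, and let $j$ be the index used to define
$\beta=\alpha(t+1)$. By (I1) we have $J_j(c_t)$. Rules (A1) and (A2), together with
(I3), show that $c_{t+1}$ lies in $R$ and agrees with $\beta$ up to $k$. Since
$\beta$ differs from all earlier addresses, (I1) holds for $t+1$. Let
$Y=R\setminus\{c_2,\dots,c_t\}$.

\medskip\noindent
\textbf{Claim:} \emph{For $j\leq i\leq k$, every $y\in Y$ agrees with $\beta$ up to
$i$ or drops below $\beta$ at some $l\leq i$.}

\medskip\noindent
For $i=j=0$ there is nothing to prove. For $i=j>0$, (I2) says that $y$ drops below
$\alpha(t)$ at some $l$. Then $\alpha_l(t)>0$, so $l\leq j$, and the claim follows
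from the definition of $\beta$. For the step from $i$ to $i+1$, let $y\in Y$ agree
with $\beta$ up to $i$, and put $w=a_{i+1}y$. If $w\in Y$, then the claim for $i$ and
(I4) give $\Eq_i(w,y)$ or $\Lex_i(w,y)$, contrary to (A3). By the first part of (A3)
we thus have $w=c_r$ with $r\leq t=\beta_{i+1}$. This proves the claim.

Now suppose that $y\in Y$ agrees with $\beta$ up to $k$. We show that $z=\prv y$
lies in $\{c_0,\dots,c_t\}$, which forces $y=c_{t+1}$. By (A1), $J_l(z)$ holds for
some $l$. All $a_iy$ are pinned, so the equations of (A2) are true for $z$. If
$l<k$, then $z=a_ky=c_{\beta_k}$, as required. If $l=k$, then $z\in R$, $z$ agrees
with $\beta$ up to $k-1$, and $a_kz=c_{\beta_k+1}$. Since $c_0,\dots,c_{t+1}$ are
distinct, the claim gives $z\notin Y$, again as required.

Together with the claim for $i=k$, this proves (I2) for $t+1$. By (I4) for $t$, we
obtain $\Lex_k(y,c_{t+1})$ for all $y\in Y\setminus\{c_{t+1}\}$, and
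$\Lex_k(c_{t+1},c_s)$ for $2\leq s\leq t$. Hence $c_{t+1}$ is pinned. Finally, apply
(A4) to $c_t$ and (A5) to the cells witnessing $\Lt(c_r,c_t)$. All right-hand sides
are pinned, and (I4) follows for $t+1$.
\end{proof}

\begin{theorem}\label{thm:hard}
CQ entailment in $\ALCOIF$ is \Ack-hard, both over finite and over arbitrary models.
\end{theorem}

\begin{proof}
We have $F_{k+1}(2)\geq F_k(k)$, and two-counter machines simulate Turing machines
with elementary overhead. It is therefore \Ack-hard to decide, given $k$ and a
deterministic two-counter machine, whether the machine reaches its accepting state
from zero counters in fewer than $T=F_k(2)$ steps (cf.\ \cite{Sch16}). We may assume
that it never blocks.

Add a concept name for every state and two functions $v_1,v_2$. Add rules saying
that $c_0$ has the initial state and that $v_1c_0,v_2c_0\in Z$. If $\Act(x)$ holds,
then the state of $x$ and the truth values of $Z(v_1x)$ and $Z(v_2x)$ determine a
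transition. For each transition, add rules that give $\nxt x$ the target state and
require $v_l(\nxt x)\doteq t$, where $t$ is $v_lx$, $\nxt(v_lx)$, or $\prv(v_lx)$,
according to the update of counter $l$. Finally, forbid the accepting state.

The counter values at time $t$ are at most $t$. By Lemma~\ref{lem:chain} and
induction on $t<T$, in every countermodel $c_t$ carries the state at time $t$, and
$v_lc_t=c_r$ where $r$ is the value of counter $l$. So the machine does not accept
in fewer than $T$ steps. Conversely, if it does not, then its run turns the intended
structure into a finite countermodel. Lemma~\ref{lem:ucq} completes the reduction.
\end{proof}

\section{Decidable querying for \ALCIQt}

We now show that a finite countermodel, if there is one, can be chosen of
Ackermannian size. Fix an $\ALCIQt$ knowledge base $\kb=(\A,\T,\E)$ and a UCQ $q$,
and let $n\geq2$ bound the number of variables in each disjunct. For relational
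structures, we write $H\to_nG$ if every substructure of $H$ with at most $n$
elements has a homomorphism to $G$. This relation is transitive.

We first encode the countermodel by permutations, which carry the counting
conditions, and by pointers, whose targets need not count them
(Section~\ref{sec:encode}). The obstacle to shrinking it is that many elements may
point to the same target. We select a bounded set of \emph{hubs} such that every
other target has a large supply of substitutes (Section~\ref{sec:hubs}). Next, we
cut the permutations into small \emph{blocks} that respect the global constraints
(Section~\ref{sec:blocks}). Finally, we connect copies of these blocks so that
pointers lead to hubs or to fresh substitutes (Sections~\ref{sec:fold}
and~\ref{sec:assemble}). The idea of using substitutes whose neighbourhoods contain
only previously fixed elements goes back to Rudolph and Glimm \cite{RG10}, who find
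them as limits in an infinite model. We find them by a sunflower argument, which
works in finite models and yields a bound.

\subsection{The construction of small countermodels}

\subsubsection{Pointer structures}\label{sec:encode}

A \emph{pointer structure} $G$ is a set with a labelling from a finite set $\Sigma$,
permutations $s_1,\dots,s_a$, and arbitrary total functions $p_1,\dots,p_a$, called
\emph{pointers}. We regard it as a relational structure, with one unary relation per
label and with the graphs of the functions as edges. Paths and cycles ignore the
direction of edges. Loops and pairs of parallel edges count as cycles. The symbols
$s_i$, $s_i^{-1}$, and $p_j$ are called \emph{slots}.

Let $\I$ be a finite or countable countermodel. The \emph{type} of $d\in\Delta^\I$
lists the subconcepts of $\kb$ true at $d$, the individual names of $d$, and the
role names with a loop at $d$. If $e\neq d$ and the set $\varrho$ of roles
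containing $(d,e)$ is non-empty, then $e$ is a \emph{neighbour} of $d$. Its
\emph{kind} consists of $\varrho$ and the type of $e$. Let $M\geq1$ bound the numbers
in successor expressions. For each kind, let $d$ \emph{select} $M$ neighbours of
this kind, or all of them if there are fewer.

Each element selects at most $\Delta$ neighbours, where $\Delta$ is $M$ times the
number of kinds. The pairs that select each other can thus be partitioned greedily
into $a=2\Delta$ matchings. Let $s_i$ swap the pairs of the $i$th matching and fix
all other elements. In each such pair, declare the slot $s_i$ \emph{used} at one end
and $s_i^{-1}$ used at the other. Let $p_1d,p_2d,\dots$ list the neighbours that $d$
selects and that do not select $d$. These slots are used at $d$, and the remaining
pointers fix $d$. The \emph{label} of $d$ records its type, its used slots, and the
kind of neighbour to which each of them leads. The result is a pointer structure
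$G$. We may also add \emph{slack elements} to $G$, which have separate labels and no
used slots, and are fixed by all functions.

A pointer structure $H\to_nG$ is \emph{decoded} into an interpretation $\J$ on its
non-slack elements as follows. Concept names, individual names, and loops are read
off the types. For each slot $\sigma$ used at $x$, we put $(x,\sigma x)$ into the
roles recorded for $\sigma$.

\begin{lemma}\label{lem:decode}
Suppose that $H\to_nG$ and that each individual name occurs in the type of exactly
one element of $H$. Then every element of $\J$ has the type recorded in its label,
$\J$ satisfies $\A$ and $\T$, and $\J\not\models q$.
\end{lemma}

\begin{proof}
Let $\sigma$ be used at $x$ with role set $\varrho$, and let $y=\sigma x$. Let
$\kappa$ be the kind consisting of $\varrho^-=\{R^-\mid R\in\varrho\}$ and the type
of $x$. The following statements hold in $G$.
\begin{enumerate}
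\item $y\neq x$, $y$ has the recorded type, and no other slot used at $x$ leads
 to $y$.
\item If $\sigma=s_i^{\pm1}$, then $s_i^{\mp1}$ is used at $y$, with kind $\kappa$.
\item If $\sigma=p_j$, then no slot used at $y$ leads to $x$, and $y$ has $M$ used
 slots of kind $\kappa$.
\end{enumerate}
They also hold in $H$, since a homomorphism from $\{x,y\}$ to $G$ would map a
violation to a violation. Consequently, the used slots of an element lead to
distinct neighbours of exactly the recorded kinds, and any further neighbour is of a
kind that already occurs $M$ times. So the number of neighbours of each kind,
truncated at $M$, is the same as for an element of $\I$ with the same label. These
numbers and the type determine the truth of $\suc(|s|\geq N)$ for $N\leq M$.
Induction on concepts shows that the types are correct, and hence $\T$ and the
concept assertions hold.

A role assertion is witnessed in $\I$ either by a loop or by a named neighbour. Such
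a neighbour is the only one of its kind and is therefore selected. So the assertion
holds in $\J$. Finally, a match of $q$ in $\J$ uses at most $n$ elements. Composing
it with a homomorphism to $G$ would give a match in $\I$.
\end{proof}

Suppose that $\I$ is finite. Apply Observation~\ref{obs:linear} to $\E$ together
with the requirement that each individual name occurs in the type of exactly one
element. Here $\boldsymbol z$ counts the elements whose types contain the relevant
concepts and names. Give each label the \emph{weight} $A\boldsymbol c$, where
$\boldsymbol c$ is the $0$-$1$ vector that it contributes to $\boldsymbol z$. For
each $l$, add $y_l$ slack elements whose label has the $l$th column of $B$ as its
weight. Writing $w(X)$ for the total weight of a finite set $X$, we have
$w(G)=\boldsymbol b$. By Lemma~\ref{lem:decode},
\begin{equation}\label{eq:goal}
\text{every finite $H\to_nG$ with $w(H)=w(G)$ decodes into a finite countermodel.}
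\end{equation}
Let $P\geq2$ bound the input size, $n$, $a$, $|\Sigma|$, the dimension of the
weights, and the absolute values of the entries of the weights and of
$\boldsymbol b$. We can take $P$ elementary in the input size. From now on,
\emph{elementary} means bounded by a fixed elementary function of $P$ and the
indicated arguments.

\subsubsection{Choosing the hubs}\label{sec:hubs}

In this step, $G$ may be infinite. Let $W$ be the set of words of length at most $n$
over the slots, including the empty word, and let $D=|W|$. Put
$N(v)=\{\omega v\mid\omega\in W\}$ and $N(X)=\bigcup_{v\in X}N(v)$. Pointers are
followed only forwards, so $|N(v)|\leq D$.

Let $L\subseteq G$ be finite. An \emph{$L$-pattern} is a relational structure over
the signature of $G$ whose universe consists of $L$ and at most $n$ further
elements, one of which is its \emph{root}. It \emph{holds at} $v$ if some
homomorphism to $G$ fixes $L$ pointwise and maps the root to $v$. We write
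$u\equiv_Lv$ if $u=v$, or if $u,v\notin L$ and the same $L$-patterns hold at $u$ and
at $v$. Equivalent elements have the same label, and $\equiv_K$ refines $\equiv_L$
if $L\subseteq K$. The number of classes is at most $\tau(|L|)$ for an increasing
elementary function $\tau$ with $\tau(\ell)\geq\ell$.

\begin{definition}
A \emph{sunflower} is a pair $(L,Y)$ such that $Y\subseteq G\setminus L$ lies in one
$\equiv_L$-class and the sets $N(y)\setminus L$ for $y\in Y$ are pairwise disjoint.
It \emph{covers} the members of that class. It is \emph{$K$-uniform} if
$L\subseteq K$ and, for all $y,y'\in Y$ and $\omega,\omega'\in W$, we have
$\omega y\equiv_K\omega y'$, and $\omega y=\omega'y$ holds iff
$\omega y'=\omega'y'$ does.
\end{definition}

The next lemma is the only non-elementary step of the construction. Its proof
iterates the maximality argument of Erd\H{o}s and Rado \cite{ER60}. Iteration is
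needed because the sunflowers must be large in terms of the \emph{final} set $K$.

\begin{lemma}\label{lem:hubs}
Let $g\geq1$ be an increasing elementary function. There are a set $K\subseteq G$
with $|K|\leq F_e(e)$ for an elementary $e$, and a family of at most $D\tau(|K|)$
sunflowers $(L,Y)$ that are $K$-uniform, satisfy $|Y|\geq g(|K|)$, and together
cover $G\setminus K$.
\end{lemma}

\begin{proof}
Put $g'(\ell)=g(\ell)(D\tau(\ell))^D$. We maintain a chain
$\emptyset=K_0\subseteq K_1\subseteq\dots\subseteq K_D$ of finite sets, all of them
initially empty. For $m<D$, a $\equiv_{K_m}$-class outside $K_m$ is \emph{open at
level $m$} if it has a member $v$ such that $N(v)$ is disjoint from
$K_{m+1}\setminus K_m$. Every $v\notin K_D$ lies in an open class, because $N(v)$
has at most $D-1$ elements in $K_D$ and there are $D$ levels.

Suppose that some class that is open at level $m$ contains no sunflower $(K_m,Y)$
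with $|Y|\geq g'(|K_D|)$. Choose a sunflower $(K_m,Y)$ in this class with $Y$
maximal, and add $N(Y)$ to each of $K_{m+1},\dots,K_D$. We call this a \emph{step of
level $m$}. By maximality, $N(v)$ meets $N(Y)\setminus K_m$ for every member $v$ of
the class, so the class is no longer open. The step therefore decreases the number
of open classes at level $m$, and it leaves the lower levels unchanged.

Call the chain \emph{$t$-bounded} if $t\geq P$ and $\tau(|K_D|)<t$. A step adds at
most $Dg'(|K_D|)$ elements. Hence there is a constant $c$ such that a step turns a
$t$-bounded chain into an $F_c(t)$-bounded one. We show by induction on $i\leq D$
that a run of consecutive steps of levels at least $D-i$, started from a $t$-bounded
chain, is finite and ends with an $F_{c+2i}(t)$-bounded chain. For $i=0$, the run is
empty. For $i+1$, it contains fewer than $t$ steps of level $D-i-1$. These cut it
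into at most $t$ runs to which the induction hypothesis applies. The resulting bound
is
\[
F_{c+2i}^{2t}(t)\leq F_{c+2i+1}^2(t)\leq F_{c+2i+2}(t).
\]

Thus the process stops, and $K=K_D$ has at most $F_{c+2D}(P+\tau(0))$ elements. Each
of the at most $D\tau(|K|)$ open classes now contains a sunflower with at least
$g'(|K|)$ members. For a member $y$, there are at most $(D\tau(|K|))^D$
possibilities for the $\equiv_K$-classes of the elements $\omega y$ and the
equalities between them. Keeping the members with the most frequent possibility
makes the sunflower $K$-uniform.
\end{proof}

\subsubsection{Cutting the permutations into blocks}\label{sec:blocks}

In this step, pointers are ignored. Let $\chi$ be a colouring of $G$ with at most
$\gamma$ colours.

\begin{definition}
A \emph{$\chi$-block} is a set $B$ with permutations $s_1,\dots,s_a$ and a map
$\mu\colon B\to G$ such that
\begin{itemize}
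\item[(B1)] $\chi(\mu(s_ix))=\chi(s_i\mu(x))$ for all $x\in B$ and all $i$;
\item[(B2)] no \emph{inexact} edge, that is, no edge $(x,s_ix)$ with
 $\mu(s_ix)\neq s_i\mu(x)$, lies on a cycle of length at most $n$.
\end{itemize}
Each $x\in B$ has the label and weight of $\mu(x)$. The block \emph{retains}
$X\subseteq G$ if $X\subseteq B$, $\mu$ is the identity on $X$, and all $s_i$-edges
of $G$ between elements of $X$ are $s_i$-edges of $B$.
\end{definition}

We combine Lemma~\ref{lem:zerosum} with two familiar ways of avoiding short cycles:
products with groups of large girth \cite{Otto04} and swapping of edges \cite{PH09}.

\begin{lemma}\label{lem:blocks}
Let $G$ be finite. There is an increasing elementary function $\theta$ such that:
\begin{itemize}
\item[(a)] every colour that occurs more than $\theta(\gamma)$ times in $G$ is the
 colour of some $\mu(x)$ in a $\chi$-block of weight zero and of size elementary
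 in $\gamma$;
\item[(b)] every $X\subseteq G$ is retained by a $\chi$-block of weight $w(G)$ and
 of size elementary in $\gamma$ and $|X|$.
\end{itemize}
\end{lemma}

\begin{proof}
Associate with $v\in G$ the vector consisting of its weight and of the numbers
\begin{equation}\label{eq:balance}
[\chi(s_iv)=c]-[\chi(v)=c]\qquad\text{for all $i$ and all colours $c$},
\end{equation}
where $[\cdot]$ is $1$ or $0$ according to the truth value. Since each $s_i$ is a
permutation, these vectors sum to $(w(G),\boldsymbol 0)$. Add the negative of this
sum to the family and apply Lemma~\ref{lem:zerosum}. We obtain a partition
$G=E_0\cup E_1\cup\dots$ into sets whose size is bounded by an elementary
$\theta(\gamma)$, with $w(E_0)=w(G)$ and $w(E_l)=0$ for $l\geq1$. The numbers
\eqref{eq:balance} sum to zero on each part. For any union $E$ of parts, the
$s_i$-edges inside $E$ can therefore be extended to a permutation $s_i'$ of $E$ with
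$\chi(s_i'v)=\chi(s_iv)$ for all $v\in E$.

Let $\Gamma$ be the symmetric group on the reduced words of length at most $n$ in
the free group with $a$ generators. Choose $g_i\in\Gamma$ extending the partial map
given by right multiplication with the $i$th generator. No non-empty reduced word of
length at most $n$ in the $g_i$ is the identity, since it moves the empty word. For
$l\geq1$, equip $\widehat E_l=E_l\times\Gamma$ with $s_i(v,g)=(s_i'v,gg_i)$ and
$\mu(v,g)=v$. This is a block of weight zero that has no cycle of length at most
$n$. A colour with more than $\theta(\gamma)$ occurrences occurs outside $E_0$,
which proves (a).

For (b), start with the union $E$ of $E_0$ and the parts that meet $X$, equipped
with the permutations $s_i'$ and with $\mu$ the identity. Consider an inexact edge
$(v,s_i'v)$. Then $s_iv\notin E$, so $s_iv\in E_l$ for some $l\geq1$. Add a fresh
copy of $\widehat E_l$, and choose an $s_i$-edge $(v',u')$ in it with
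$\mu(u')=s_iv$. Replace the two edges by $(v,u')$ and $(v',s_i'v)$. This preserves
bijectivity, (B1), and the weight. After doing so for all inexact edges of $E$,
every inexact edge has an endpoint in an added copy. A cycle through it either stays
in that copy, or contains a path in the copy from $u'$ to $v'$ that avoids the
removed edge. In both cases it is longer than $n$.
\end{proof}

\subsubsection{Unfolding and folding}\label{sec:fold}

A \emph{system} consists of finitely many relational structures, called its
\emph{components}, and two kinds of additional edges. One component is the
\emph{main} one and contains a set $K$ of \emph{hubs}. Each other component has a
distinguished \emph{entry}. A \emph{hub edge} leads from an element of a component
to a hub. A \emph{link} leads from an element of a component to an entry. Links may
carry several relation symbols, and parallel links are allowed.

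A \emph{route} is a sequence of links that starts in the main component, such that
each further link starts in the component where the previous one ends. The
\emph{unfolding} $U$ contains, for each route $\pi$, a copy of the component where
$\pi$ ends. The empty route gives the main component. In the copy for $\pi$, hub
edges lead to the hubs, and a link $\ell$ leads to the entry of the copy for
$\pi\ell$. Thus the copies form a tree.

The \emph{folding} $H$ identifies the copies for two routes if both are longer than
$n$, their lengths are congruent modulo $n+1$, and their last $n$ links coincide.
This identification is compatible with appending a link. It is a variant of the
bounded-history constructions in \cite{Ros11,BBR20}. If there are $\lambda$ links,
then $H$ consists of at most $(n+2)(\lambda+1)^n$ copies. As in $U$, different links
starting in the same copy lead to different copies.

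\begin{lemma}\label{lem:fold}
$H\to_nU$.
\end{lemma}

\begin{proof}
We map hubs to themselves. It suffices to map every connected set
$S\subseteq H\setminus K$ of at most $n$ elements, together with its edges to and
from hubs. If $S$ meets the copy for a route of length at most $1$, then it meets
only copies for routes of length at most $n$. These are not identified with any
others, and the identity map works.

Otherwise, no edge leads from a hub to $S$. On a cycle in $S$, the number of forward
links minus the number of backward links is divisible by $n+1$, and is hence zero.
So there is a map $\hgt\colon S\to\{0,\dots,n-1\}$ with minimum $0$ that increases
by one along links and is constant along the other edges. For $x\in S$, let $\pi_x$
consist of the last $\hgt(x)$ links of a route of its copy. Identification preserves
the last $n$ links and the minimum of $n$ and the length. Moving along edges from an
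element of height $0$, we therefore see that all $\pi_x$ are well defined, and that
$\pi_y=\pi_x\ell$ whenever a link $\ell$ leads from $x$ to $y$. Consequently, all
$\pi_x$ start in the same component, where an empty $\pi_x$ is taken to start in the
component of $x$. Choose a route $\pi$ that ends in this component, and map $x$ to
the corresponding element of the copy for $\pi\pi_x$. This preserves all relations.
\end{proof}

\subsubsection{Restoring the pointers}\label{sec:assemble}

Let $G$ be finite. Apply Lemma~\ref{lem:hubs} with
$g(\ell)=\theta((n+1)\tau(\ell))+1$. For each of the resulting sunflowers
$\Phi=(L,Y)$, define
\[
\rho_\Phi(v)=\min\bigl(\{n\}\cup\{|\omega|\mid\omega\in W,\ v\in\omega Y\}\bigr),
\qquad
\chi_\Phi(v)=([v]_{\equiv_K},\ \rho_\Phi(v)).
\]
The value of $\rho_\Phi$ increases by at most one when a slot is applied.

Every colour $c$ of an element $\omega y\notin L$ with $y\in Y$ and $\omega\in W$
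occurs at least $|Y|$ times. Indeed, by uniformity the elements $\omega y'$ for
$y'\in Y$ are $\equiv_K$-equivalent, so they lie outside $L$. Each of them thus
belongs to $N(y'')$ only for $y''=y'$. Hence they are distinct, and uniformity shows
that they have the same value of $\rho_\Phi$. By Lemma~\ref{lem:blocks}(a), we can
choose a $\chi_\Phi$-block $B(\Phi,c)$ of weight zero with an entry $x$ such that
$\chi_\Phi(\mu(x))=c$. We call these blocks \emph{$\Phi$-blocks}.

We form a system whose components are all these blocks and a main block, with hubs
$K$. The main block is given by Lemma~\ref{lem:blocks}(b) for the colouring by
$\equiv_K$-classes and $X=N(K)$. The hubs keep the pointers that they have in $G$;
these stay inside the main block. For any other element $x$ of a block and any $j$,
let $v=\mu(x)$ and $h=p_jv$, and define the $p_j$-edge of $x$ as follows.
\begin{itemize}
\item[(P1)] Suppose that $x$ lies in a $\Phi$-block with $\Phi=(L,Y)$, and that
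 $\rho_\Phi(v)<n$. Then $h\in N(Y)$. If $h\in L$, use a hub edge to $h$. If not, use
 a link to $B(\Phi,\chi_\Phi(h))$.
\item[(P2)] In all other cases, use a hub edge to $h$ if $h\in K$. If $h\notin K$,
 choose a sunflower $\Psi=(L,Y)$ covering $h$ and some $y\in Y$, and use a link to
 $B(\Psi,\chi_\Psi(y))$.
\end{itemize}
The unfolding $U$ and the folding $H$ of this system are pointer structures. The map
$\mu\colon U\to G$ preserves all labels and all edges incident with hubs.

\begin{lemma}\label{lem:unfold}
$U\to_nG$.
\end{lemma}

\begin{proof}
It suffices to prove the following claim, since the resulting homomorphisms agree
on $K$.

\medskip\noindent
\textbf{Claim:} \emph{Let $S\subseteq U\setminus K$ be connected with $|S|\leq n$,
and let $x\in S$ lie in the topmost copy that $S$ meets. Then the $K$-pattern
induced by $S\cup K$, with root $x$, holds at $\mu(x)$.}

\medskip\noindent
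We use induction on $|S|$. Call an edge in $S$ \emph{loose} if it is a link or an
inexact edge. By (B2) and the tree shape of $U$, no loose edge lies on a cycle in
$S$. Let $S_0$ be the set of elements reachable from $x$ in $S$ without using loose
edges. Then $\mu$ is a homomorphism on $S_0\cup K$.

Each connected component $S'$ of $S\setminus S_0$ is joined to $S_0$ by exactly one
edge. This edge is loose, and its ends are some $z\in S_0$ and some $x'\in S'$ in
the topmost copy that $S'$ meets. By induction, the pattern on $S'\cup K$ with root
$x'$ holds at $\mu(x')$. We have to find a homomorphism of this pattern that fixes
$K$ and also preserves the joining edge when $z$ is mapped to $\mu(z)$.

First, let the joining edge be an $s_i$-edge or a link given by (P1). By (B1) or
(P1), there is an edge of $G$ with the same symbol and direction between some
$u\equiv_K\mu(z)$ and some $u'\equiv_K\mu(x')$. The pattern holds at $u'$. Add $z$
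and the joining edge to it, and make $z$ the root. The new pattern has at most $n$
elements outside $K$ and holds at $u$. Hence it holds at $\mu(z)$, as required.

Second, let the joining edge be a link given by (P2), with $\Psi=(L,Y)$. It leads
from $z$ to $x'$, and we have $\mu(x')\equiv_Lh=p_j\mu(z)$ and
$\rho_\Psi(\mu(x'))=0$. Every element of $S'$ is reached from $x'$ by a simple path
in $S'$ of length less than $n$, and this path traverses links only forwards. By
(B1) and (P1), induction along the path shows that it stays in copies of
$\Psi$-blocks, and that $\rho_\Psi\circ\mu$ is at most $l$ after $l$ steps. Thus all
pointers of elements of $S'$ are given by (P1), and the only hubs adjacent to $S'$
lie in $L$. The $L$-pattern on $S'\cup L$ with root $x'$ holds at $\mu(x')$, and
therefore at $h$. Extending a witnessing homomorphism by the identity on
$K\setminus L$ gives what is required.
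\end{proof}

\subsection{Deciding query entailment in Ackermannian time}

We can now collect the results of the construction.

\begin{proposition}\label{prop:small}
If $\kb$ and $q$ have a finite countermodel, then they have one with at most
$F_e(e)$ elements, where $e$ is elementary in the size of $\kb$ and $q$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:fold} and~\ref{lem:unfold}, we have $H\to_nG$. The folding
contains the main block once, and all other blocks have weight zero. Hence
$w(H)=w(G)$, and \eqref{eq:goal} applies. The number and the sizes of the blocks are
elementary in $|K|$, and so are the number of links and the size of $H$.
Lemma~\ref{lem:hubs} bounds $|K|$.
\end{proof}

Testing all interpretations up to this size decides finite entailment. Together with
Theorem~\ref{thm:hard}, this gives our main result.

\begin{theorem}\label{thm:finite}
Finite entailment of CQs and of UCQs from $\ALCIQt$ knowledge bases with arbitrary
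ECBoxes is \Ack-complete. The same holds for $\ALCOIF$, $\ALCHOIQ$, and
$\ALCHOIQ b$.
\end{theorem}

To treat arbitrary models, only Lemma~\ref{lem:blocks} has to be replaced.

\begin{theorem}\label{thm:arbitrary}
Over arbitrary models, entailment of CQs and of UCQs is \Ack-complete for $\ALCOIF$,
$\ALCHOIQ$, and $\ALCHOIQ b$, and more generally for $\ALCIQt$ with nominal ECBoxes.
\end{theorem}

\begin{proof}
The lower bound is Theorem~\ref{thm:hard}. Being a countermodel is a first-order
property, so we may start from a finite or countable countermodel. Let $G$ be its
encoding, without weights or slack elements. Let $X_0$ consist of the named elements
and the instances of the concepts $C$ for which $|C|=1$ occurs in $\E$.

Consider a colouring $\chi$ with at most $\gamma$ colours and a finite set
$X\supseteq X_0$. Form the vectors \eqref{eq:balance} using only the colours that
occur finitely often. Only finitely many of these vectors are non-zero, and their
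sum is zero. Partition them by Lemma~\ref{lem:zerosum}, treat each zero vector as a
part of its own, and let $B_0$ be the union of the parts that meet $X$. Then
$|B_0|\leq\theta(\gamma)|X|$. Moreover, $E=G\setminus B_0$ satisfies
$\chi(s_iE)=\chi(E)$ for all $i$. Indeed, a colour with finitely many occurrences
occurs equally often in $E$ and in $s_iE$, and any other colour occurs in both of
these cofinite sets.

We can therefore complete a partial block by growing trees over $E$. Let
$\mu(x)\in E$. If $x$ lacks an $s_i$-successor, give it a new one, whose $\mu$-value
is an element of $E$ of colour $\chi(s_i\mu(x))$. If it lacks an $s_i$-predecessor,
give it a new one, whose $\mu$-value is some $u\in E$ with
$\chi(s_iu)=\chi(\mu(x))$. Repeating this forever gives the following substitutes
for Lemma~\ref{lem:blocks}.
\begin{itemize}
\item[(a)] Let $X=X_0$. A colour with more than $\theta(\gamma)|X_0|$ occurrences is
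 the colour of some $v\in E$. Growing from a single copy of $v$ gives a block that is
 a tree and whose $\mu$-values avoid $X_0$.
\item[(b)] Start with $B_0$ and the $s_i$-edges of $G$ inside it. For each $s_i$-edge
 between $B_0$ and $E$, attach a new copy of its end in $E$, and grow from there. The
 resulting block retains $X$. Outside $B_0$ it is a forest whose $\mu$-values avoid
 $X_0$.
\end{itemize}
Now carry out Section~\ref{sec:assemble} with
$g(\ell)=\theta((n+1)\tau(\ell))|X_0|+1$ and a main block retaining
$N(K)\cup X_0$. The proof of Lemma~\ref{lem:unfold} does not use finiteness of the
blocks, so $U\to_nG$. Each element of $X_0$ has exactly one $\mu$-preimage in $U$.
By Lemma~\ref{lem:decode}, $U$ decodes into a countermodel. Deleting the set $B_0$
of the main block leaves a forest. This countermodel thus has treewidth at most
$|B_0|+1\leq F_e(e)$ for an elementary $e$.

Given a first-order sentence and a number $k$, it is decidable whether the sentence
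has a finite or countable model of treewidth at most $k$ \cite{Cou89}. The procedure
translates the question into monadic second-order logic over the infinite binary
tree and applies Rabin's theorem \cite{Rab69}. Both steps are primitive recursive,
which gives the upper bound.
\end{proof}

\section{Querying for \ALCSCC{} with arbitrary ECBoxes}

We return to the logic of \cite{BBR20}. Without inverse roles, no permutations are
needed, and exponentially many hubs suffice. Fix an $\ALCSCC$ knowledge base
$\kb=(\A,\T,\E)$ and a UCQ $q$, with $n$ as before. In this section, the \emph{type}
of an element is the set of subconcepts of $\kb$ true at it, and \emph{exponential}
refers to a bound $2^{p}$, where $p$ is a fixed polynomial in the input size.
Whether a finite interpretation satisfies $\E$ depends only on its multiset of
types.

\begin{lemma}\label{lem:split}
Let $\phi$ be as in Observation~\ref{obs:linear}. Suppose that each element $x$ of a
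finite set $X$ carries a $0$-$1$ vector $\boldsymbol c(x)$, and that the sum
$\boldsymbol c(X)$ satisfies $\phi$. Then $X$ is the disjoint union of sets
$X_0,\dots,X_m$ of size at most exponential in $\phi$ such that
$\boldsymbol c(X_0)+\sum_{i\geq1}k_i\boldsymbol c(X_i)$ satisfies $\phi$ for all
$k_1,\dots,k_m\in\Nat$.
\end{lemma}

\begin{proof}
Write $A\boldsymbol c(X)+B\boldsymbol y=\boldsymbol b$ as in
Observation~\ref{obs:linear}. Apply Lemma~\ref{lem:zerosum} to the vectors
$A\boldsymbol c(x)$, $y_l$ copies of the $l$th column of $B$ for each $l$, and
$-\boldsymbol b$. Let $X_0$ come from the part containing $-\boldsymbol b$.
\end{proof}

A \emph{$K$-forest} is a possibly infinite interpretation of finite out-degree with
a finite set $K$ of hubs, such that $K$ contains all named elements, every element
outside $K$ has exactly one predecessor, and every directed cycle meets $K$. Finite
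out-degree ensures that $\ALCSCC$ concepts can be evaluated.

\begin{lemma}\label{lem:forest}
If there is a finite countermodel, then there are a $K$-forest $U$ and a multiset
$\boldsymbol z$ of types such that
\begin{itemize}
\item[(F1)] $|K|$, $|\boldsymbol z|$, and the out-degree of $U$ are at most
 exponential;
\item[(F2)] $U$ satisfies $\A$ and $\T$, and $U\not\models q$;
\item[(F3)] every type realized outside $K$ occurs in $\boldsymbol z$;
\item[(F4)] every type in $\boldsymbol z$ is realized in $K$, and the multiset of
 types of $K$ plus $k\cdot\boldsymbol z$ satisfies $\E$ for all $k\in\Nat$.
\end{itemize}
\end{lemma}

\begin{proof}
For each element $d$ of the countermodel, apply Lemma~\ref{lem:split} to its set of
successors. The vectors record membership in the set terms of $\kb$, where set
constraints are first rewritten as cardinality constraints. The formula states which
successor expressions hold at $d$ and which do not. Keep the edges from $d$ to $X_0$
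and to the parts containing named elements, and delete its other outgoing edges. By
induction on concepts, all types are unchanged. We thus have a countermodel of at
most exponential out-degree.

Next, apply Lemma~\ref{lem:split} to the whole domain and $\E$. For each type
realized outside $X_0$, mark one part $X_i$ with $i\geq1$ that realizes it. Let
$\boldsymbol z$ be the multiset of types in the marked parts. Let $K$ be the union
of $X_0$, the marked parts, and the parts containing named elements. Then (F4)
holds. Obtain $U$ by unravelling from $K$: edges into $K$ are kept, and each
successor outside $K$ is replaced by a fresh copy. Mapping copies to their originals
is a homomorphism that preserves types, so (F1)--(F3) hold.
\end{proof}

\paragraph{Rolling up the query.}
Given $K$, let $Q$ be the set of all queries that arise from a disjunct of $q$ by
identifying variables and replacing variables with hubs, and in which every variable
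has at most one predecessor and every directed cycle contains a hub. There are at
most exponentially many of them. A $K$-forest satisfies $q$ iff it satisfies a
member of $Q$. By the usual rolling-up technique (see, e.g., \cite{Lutz08}), each
member of $Q$ is equivalent to a conjunction of statements $C(h)$ with $h\in K$ and
$\exists x.C(x)$. The concepts $C$ are built from $\top$, concept names, and
nominals $\{h\}$, using $\sqcap$ and restrictions
$\exists(r_1\cap\dots\cap r_l).C'$. Let $\mathcal C$ consist of the subconcepts of
these concepts and of $\kb$. This set has at most exponential size. An
\emph{extended type} is a subset of $\mathcal C$ that respects the Boolean
connectives and the inclusions of $\T$.

\paragraph{The algorithm.}
Go through all choices, within the bounds of (F1), of a set $K$, an interpretation
of the individual names in $K$, an extended type $t_h$ for each $h\in K$, a multiset
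$\boldsymbol z$ of types, and a set $\mathcal N\subseteq\mathcal C$ of concepts that
are to be empty. For each choice, proceed as follows.
\begin{enumerate}
\item Check (F4) and the concept assertions. Check that each $t_h$ is disjoint from
 $\mathcal N$ and contains a nominal of $\mathcal C$ iff this nominal is $\{h\}$.
 Check that every member of $Q$ has a conjunct $C(h)$ with $C\notin t_h$, or a
 conjunct $\exists x.C(x)$ with $C\in\mathcal N$.
\item Let $\Theta$ be the set of extended types that are disjoint from $\mathcal N$,
 contain no nominal, and restrict to a type in $\boldsymbol z$. A \emph{support} for
 an extended type $t$ is a list of successors whose length is within the bound of
 (F1). Each successor is given by a non-empty set of role names and by a member of
 $\Theta$ or a hub, with no hub listed twice. The list must make true exactly those
 successor expressions and existential restrictions of $\mathcal C$ that belong to
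 $t$. Remove members without a support from $\Theta$ as long as there are any.
\item Accept if all checks succeed and every $t_h$ has a support that includes the
 edges from $h$ required by the role assertions.
\end{enumerate}

\begin{lemma}
The algorithm accepts for some choice iff there is a finite countermodel.
\end{lemma}

\begin{proof}
Given a finite countermodel, take $U$ and $\boldsymbol z$ from
Lemma~\ref{lem:forest}, and let $\mathcal N$ consist of the concepts of $\mathcal C$
that are empty in $U$. The extended types realized outside $K$ are never removed, so
this choice is accepted.

Conversely, consider an accepted choice and fix supports for the hubs and the
remaining members of $\Theta$. They define a system in the sense of
Section~\ref{sec:fold}. Its main component is $K$, it has a one-element component
for each member of $\Theta$, and each listed successor gives a hub edge or a link.
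Concept names are interpreted according to the extended types. In both the unfolding
$U$ and the folding $H$, every element has exactly the successors listed in its
support. By induction on concepts, it has the extended type assigned to it. Hence
$H$ satisfies $\A$ and $\T$, and the $K$-forest $U$ satisfies no member of $Q$. Thus
$U\not\models q$, and $H\not\models q$ by Lemma~\ref{lem:fold}.

We satisfy $\E$ by duplicating elements, as in \cite{BBR20}. A \emph{duplicate} of a
hub is a new element with the same concept names and successors, and with no
predecessors. It has the type of the hub, changes no other type, and creates no
match, since it can be mapped back to the hub. As $H$ is finite, the multiset of
types of $H\setminus K$ is contained in $k\cdot\boldsymbol z$ for some $k$. By (F4),
we can add duplicates until it equals $k\cdot\boldsymbol z$, and then $\E$ holds.
\end{proof}

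\begin{theorem}\label{thm:alcscc}
Finite entailment of CQs and of UCQs from $\ALCSCC$ knowledge bases with arbitrary
ECBoxes is \TwoExp-complete.
\end{theorem}

\begin{proof}
Choices, extended types, and supports all have descriptions of exponential length,
so there are at most doubly exponentially many of each. The last condition in (F4)
concerns a quantifier-free Presburger formula of polynomial size in the single
variable $k$, and can be tested in exponential time. This gives the upper bound. CQ
entailment is already \TwoExp-hard for $\dl{ALC}$ with nominals \cite{NOS16}, also
over finite models (see \cite{GIM18}), and ECBoxes express nominals.
\end{proof}

\section{Conclusion}

The restriction to ERCBoxes in \cite{BBR20} is needed for the \textsc{ExpTime}
bound, but not for decidability: arbitrary ECBoxes cost exactly one exponential.
Once inverse roles are present as well, the answer depends on the local constraints.
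Comparing two local counts makes finite query entailment undecidable, whereas
comparing local counts with constants makes it \Ack-complete. The latter result
determines the complexity of query entailment for all DLs between $\ALCOIF$ and
$\ALCHOIQ b$, over finite as well as over arbitrary models. The lower bound carries
over to more expressive DLs, including those underlying OWL~DL and OWL~2~DL.

Our bounds concern combined complexity, and the \Ack-hardness proof uses growing
TBoxes and queries. We have not determined the data complexity for $\ALCIQt$. We
also leave open whether Theorem~\ref{thm:finite} extends to local constraints of the
form $\suc(N\,\mathsf{dvd}\,|s|)$, and whether finite entailment is decidable for
$\dl{SOIF}$, a question raised in \cite{GIM18}.

\begin{thebibliography}{99}\small

\bibitem{Baad17} F.~Baader. A new description logic with set constraints and
cardinality constraints on role successors. In \emph{Proc.\ FroCoS}, 2017.

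\bibitem{BBR20} F.~Baader, B.~Bednarczyk, and S.~Rudolph. Satisfiability and query
answering in description logics with global and local cardinality constraints. In
\emph{Proc.\ ECAI}, 2020. Full version: arXiv:2002.06072.

\bibitem{BDB19} F.~Baader and F.~De~Bortoli. On the expressive power of description
logics with cardinality constraints on finite and infinite sets. In
\emph{Proc.\ FroCoS}, 2019.

\bibitem{BaEc17} F.~Baader and A.~Ecke. Extending the description logic $\dl{ALC}$
with more expressive cardinality constraints on concepts. In \emph{Proc.\ GCAI},
2017.

\bibitem{BOPT21} B.~Bednarczyk, M.~Or{\l}owska, A.~Pacanowska, and T.~Tan. On
classical decidable logics extended with percentage quantifiers and arithmetics. In
\emph{Proc.\ FSTTCS}, 2021. arXiv:2106.15250.

\bibitem{BLPT26} M.~Benedikt, C.-H.~Lu, A.~Perry, and T.~Tan. Deciding two-variable
logic with global and local Presburger quantification. arXiv:2610.39108, 2026.

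\bibitem{BLT25} M.~Benedikt, C.-H.~Lu, and T.~Tan. Analysis of logics with
arithmetic. arXiv:2508.03574, 2025.

\bibitem{Cou89} B.~Courcelle. The monadic second-order logic of graphs, II: Infinite
graphs of bounded width. \emph{Math.\ Systems Theory} 21, 1989.

\bibitem{EW20} F.~Eisenbrand and R.~Weismantel. Proximity results and faster
algorithms for integer programming using the Steinitz lemma.
\emph{ACM Trans.\ Algorithms} 16, 2020.

\bibitem{ER60} P.~Erd\H{o}s and R.~Rado. Intersection theorems for systems of sets.
\emph{J.\ London Math.\ Soc.} 35, 1960.

\bibitem{GKL11} B.~Glimm, Y.~Kazakov, and C.~Lutz. Status $\dl{QIO}$: An update. In
\emph{Proc.\ DL}, 2011.

\bibitem{GIM18} T.~Gogacz, Y.~Ib\'a\~nez-Garc\'ia, and F.~Murlak. Finite query
answering in expressive description logics with transitive roles. In
\emph{Proc.\ KR}, 2018. arXiv:1808.03130.

\bibitem{GS80} V.~S.~Grinberg and S.~V.~Sevast'yanov. Value of the Steinitz
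constant. \emph{Funct.\ Anal.\ Appl.} 14, 1980.

\bibitem{Lutz08} C.~Lutz. The complexity of conjunctive query answering in
expressive description logics. In \emph{Proc.\ IJCAR}, 2008.

\bibitem{Mat93} Y.~Matiyasevich. \emph{Hilbert's Tenth Problem}. MIT Press, 1993.

\bibitem{NOS16} N.~Ngo, M.~Ortiz, and M.~\v{S}imkus. Closed predicates in
description logics: Results on combined complexity. In \emph{Proc.\ KR}, 2016.

\bibitem{Otto04} M.~Otto. Modal and guarded characterisation theorems over finite
transition systems. \emph{Ann.\ Pure Appl.\ Logic} 130, 2004.

\bibitem{PH09} I.~Pratt-Hartmann. Data-complexity of the two-variable fragment with
counting quantifiers. \emph{Inform.\ and Comput.} 207, 2009.

\bibitem{Rab69} M.~O.~Rabin. Decidability of second-order theories and automata on
infinite trees. \emph{Trans.\ Amer.\ Math.\ Soc.} 141, 1969.

\bibitem{Ros11} R.~Rosati. On the finite controllability of conjunctive query
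answering in databases under open-world assumption.
\emph{J.\ Comput.\ System Sci.} 77, 2011.

\bibitem{Rud16} S.~Rudolph. Undecidability results for database-inspired reasoning
problems in very expressive description logics. In \emph{Proc.\ KR}, 2016.

\bibitem{RG10} S.~Rudolph and B.~Glimm. Nominals, inverses, counting, and
conjunctive queries or: Why infinity is your friend!
\emph{J.\ Artif.\ Intell.\ Res.} 39, 2010.

\bibitem{Sch16} S.~Schmitz. Complexity hierarchies beyond Elementary.
\emph{ACM Trans.\ Comput.\ Theory} 8, 2016.

\end{thebibliography}

\end{document}
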